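\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\e{\varepsilon}
\def\bg{\bar g}
\def\calX{\mathcal{X}}
\def\calC{\mathcal{C}}
\def\calD{\mathcal{D}}
\def\calN{\mathcal{N}}

\begin{document}

\title[Naked singularities from smooth data]{Naked singularities from smooth data\\ for a self-gravitating scalar field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the spherically symmetric Einstein equations coupled to a real massless scalar field,
$$
\mathrm{Ric}=2\,d\phi\otimes d\phi,\qquad \Box\phi=0,
$$
with smooth asymptotically flat data on an outgoing light cone. We prove that a solution for which $2m/r$ is close to $1$ at one point never radiates all its mass. Every other solution is either small or singular by a Bondi time which is explicit in terms of the data.

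It follows that every continuous family of data leading from dispersion to collapse passes through a naked singularity. In particular, each nonzero smooth compactly supported profile has a multiple whose development has unbounded curvature and incomplete future null infinity.
\end{abstract}

\maketitle

\section{Introduction and Main results}

The subject of this paper is the characteristic initial value problem
\begin{equation}\label{E1}
\begin{cases}
Dh=\dfrac{g-\bg}{2r}\,(h-\bar h) & \textrm{for}\ u>0,\ r>0,\\
h(0,r)=h_0(r) & \textrm{for}\ r\ge 0,
\end{cases}
\end{equation}
where a bar denotes the mean value $\bar f(u,r)=\frac1r\int_0^rf(u,\rho)\,d\rho$ and
$$
g=\exp\Big(-\int_r^\infty(h-\bar h)^2\,\frac{d\rho}{\rho}\Big),\qquad
D=\partial_u-\frac12\bg\,\partial_r .
$$
The data belong to the space $\calX$ of real functions satisfying:
\begin{enumerate}
\item[(H1)] $h_0\in C^\infty[0,\infty)$ and $h_0(r)\to0$ as $r\to\infty$.
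\item[(H2)] $h_0'(r)=O(r^{-4})$ and $h_0''(r)=O(r^{-4})$ as $r\to\infty$.
\end{enumerate}
We give $\calX$ the norm $\|h_0\|=\sup_{r\ge0}(1+r)^4|h_0'(r)|$.

Christodoulou \cite{C86} showed that \eqref{E1} is equivalent to the spherically symmetric Einstein-scalar field system with a regular centre. The field and the metric are
$$
\phi=\bar h,\qquad \mathbf g=-g\bg\,du^2-2g\,du\,dr+r^2d\sigma_{S^2}.
$$
The level sets of $u$ are outgoing light cones, and $u$ is the Bondi time. The mass ratio, the Hawking mass and the Bondi mass are
$$
\mu=1-\frac{\bg}{g},\qquad m=\frac{r\mu}{2},\qquad M(u)=\lim_{r\to\infty}m(u,r).
$$
We write $[0,u_*)$ for the maximal interval of existence of the solution.

Following \cite{C99b} and \cite[Definition 1.1]{RS23}, we say that the maximal globally hyperbolic development of the data contains a {\it naked singularity} if its future null infinity is incomplete. Here this means that the ingoing radial null geodesics which leave the initial cone at radius $r_0$ with tangent $D$ have affine length bounded uniformly as $r_0\to\infty$.

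Small data disperse \cite{C86}. A positive final Bondi mass leads to a black hole \cite{C87}, and a sufficient concentration of mass produces trapped surfaces \cite{C91}. Naked singularities were constructed in \cite{C94} and shown to be unstable in a rough class of data in \cite{C99a}. Their stability under more regular perturbations is studied in \cite{SZ26,Z26a}, and charged analogues are obtained in \cite{Z26b}. The examples of \cite{C94} are self-similar, and their data are only of class $C^{1,\alpha}$, with $\alpha<1/2$, across the past light cone of the singularity. The vacuum examples of \cite{RS23} have limited regularity as well, in contrast with the fluid examples of \cite{GHJ23}.

Whether {\it smooth} data for the scalar field can form a naked singularity has been an open problem; see \cite{CK24} and the recent account in \cite{Z26a}. The numerical experiments of Choptuik \cite{Ch93} indicate that this happens at the threshold between dispersion and black hole formation (see also \cite{GM07}). Two rigorous results come closest. Reiterer and Trubowitz \cite{RT19} gave a computer-assisted construction of Choptuik's solution in a neighborhood of the causal past of its singular point. Cicortas and Kehle \cite{CK24} constructed exterior naked singularity regions which are smooth on the past light cone, and left open the attachment of a smooth interior. Neither result gives smooth asymptotically flat data whose development has incomplete null infinity. For cosmic censorship in the $2+1$ dimensional problem we refer to \cite{Ci26}.

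In this work we answer the question affirmatively, and we show that all threshold solutions are naked singularities. Put $\delta=e^{-36}/100$ and
\begin{align*}
\calD&=\{h_0\in\calX\ |\ u_*=\infty\ \textrm{and}\ M(u)\to0\ \textrm{as}\ u\to\infty\},\\
\calC&=\{h_0\in\calX\ |\ \mu>1-\delta\ \textrm{at some point of the solution}\},\\
\calN&=\calX\setminus(\calC\cup\calD).
\end{align*}
We call the solutions with data in $\calD$ {\it dispersive}.

\begin{theorem}\label{THA}
There exists an absolute constant $\e\in(0,1/20)$ with the following property. Let $h_0\in\calX$ and let $U>0$ be so large that
\begin{equation}\label{EU}
M(0)\le\e U\quad\textrm{and}\quad r^4|h_0'(r)|\le\e^2U^3\ \ \textrm{for all}\ r\ge U/20 .
\end{equation}
Then:
\begin{enumerate}
\item[(i)] If $h_0\in\calC$, then $\inf_{u<u_*}M(u)>0$. In particular $\calC\cap\calD=\emptyset$.
\item[(ii)] If $h_0\notin\calC$ and $u_*>U$, then $h_0\in\calD$. The spacetime is future causally geodesically complete, and
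$$
|h|\le C(1+u+r)^{-3},\qquad |h_r|\le C(1+u+r)^{-4}
$$
for some $C$ depending on $h_0$.
\item[(iii)] The sets $\calC$ and $\calD$ are open and nonempty.
\item[(iv)] If $h_0\in\calN$, then $u_*\le U$ and $2m/r\le1-\delta$ for all $u<u_*$. The Kretschmann scalar tends to infinity along a sequence $(u_n,r_n)\to(u_*,0)$, and the maximal development contains a naked singularity.
\end{enumerate}
\end{theorem}

\begin{remark}
(i) Luk and Oh \cite{LO15} proved that a future complete solution either decays at the sharp rate or blows up at infinity in a scale-invariant norm. By Theorem~\ref{THA}~(i)--(ii), every global solution with data in $\calX$ and zero final mass decays.\\
(ii) We make no claim about self-similarity or universality of the solutions in Theorem~\ref{THA}~(iv), nor about the uniqueness of the threshold in a given family. The theorem does not contradict weak cosmic censorship, which concerns generic data.
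\end{remark}

The existence of naked singularities is a consequence of Theorem~\ref{THA}.

\begin{corollary}\label{C0}
The following hold:
\begin{enumerate}
\item[(i)] Let $s\mapsto h_0^s$, $s\ge0$, be a continuous path in $\calX$ which starts in $\calD$ and does not remain in $\calD$. Let $s_*=\inf\{s\ |\ h_0^s\notin\calD\}$. Then $s_*>0$ and $h_0^{s_*}\in\calN$. As $s\uparrow s_*$, the dispersive solutions $h^s$ converge to $h^{s_*}$ in norm, locally uniformly in $u\in[0,u_*)$, and their maximal curvature tends to infinity.
\item[(ii)] For every $h_1\in\calD$ and every $h_2\in\calX\setminus\{0\}$ there exists $s_*>0$ such that $h_1+s_*h_2\in\calN$.
\end{enumerate}
\end{corollary}

We now describe the method. Its scheme has a loose parallel in the work of Ghergu and Miyamoto \cite{GM20} on rupture solutions of MEMS equations, although none of their lemmas is needed. They obtain a singular solution as a limit of regular solutions, without an ansatz or a fixed point argument. They then control solutions by a generalized Emden transformation centred at the singular point, which leads to a limit problem with no nontrivial bounded orbit.

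In our setting the regular solutions are the dispersive ones, and the Emden transformation, centred at the point $(U,0)$, is
\begin{equation}\label{Emden}
e^{z(t)}=\frac{m(u,U-u)}{U-u}\quad\textrm{and}\quad t=-\log\Big(1-\frac uU\Big).
\end{equation}
If $U$ is large, then $z(0)$ is very negative. When $z$ is very negative, a blow-up at the scale of the mass leads to a limit problem without radiation. There the field must vanish, so it cannot carry the mass. Lemma~\ref{S4L2} is a quantitative form of this statement. It forces $z(t)\to-\infty$ at a linear rate, and the solution is then small on the cone $u=U$. Thus all dispersive solutions near a given datum are small {\it at the same time} $U$. A limit of them which survived beyond that time would disperse too.

The idea of interpolating between dispersion and collapse is Choptuik's \cite{Ch93}. The bound on $\mu$ in Lemma~\ref{S3L2} adapts the mechanism of Christodoulou's trapped surface theorem \cite{C91}, and Lemma~\ref{S4L2} is a local, quantitative relative of his dispersion theorem in \cite{C87}.

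Section~2 contains examples. In Section~3 we collect the basic properties of solutions and prove the bound on $\mu$. The decay of $z$ is established in Section~4. Theorem~\ref{THA} is proved in Section~5, and Corollary~\ref{C0} in Section~6.

\section{Examples}

We describe the data by $\phi_0=\bar h_0$, so that $h_0=(r\phi_0)'$.

\subsection{Example 1}
Let $\phi_0\in C_c^\infty(0,\infty)$ be nonzero and supported in $(0,R]$. The data $s\phi_0$ are flat near the vertex and Schwarzschildean for $r\ge R$. For every $s$ we have $M(0)=m(0,R)<R/2$, so \eqref{EU} holds with $U=R/\e$. Theorem~\ref{THA} and Corollary~\ref{C0} give:

\begin{proposition}
There exists $s_*>0$ such that:
\begin{enumerate}
\item[(i)] the solution with data $s\phi_0$ is dispersive for $0\le s<s_*$;
\item[(ii)] the smooth compactly supported data $s_*\phi_0$ form a naked singularity, at a Bondi time $u_*\le R/\e$.
\end{enumerate}
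\end{proposition}

\subsection{Example 2}
The profiles $\phi_0=e^{-r^2}$ and $\phi_0=(1+r^2)^{-1/2}$ satisfy (H1)--(H2). Hence naked singularities also form from real analytic data.

\subsection{Example 3}
Let $h_1\in\calD$ and $0<r_1<r_2$. In Corollary~\ref{C0}~(ii) take $h_2=(r\psi)'$ with $0\ne\psi\in C_c^\infty(r_1,r_2)$. Thus any dispersive data can be turned into data for a naked singularity by a smooth change of $\phi_0$ in a prescribed annulus.

\section{Regular solutions}

We set
$$
\theta=h-\bar h=r\phi_r,\qquad Q=r\theta,\qquad w=h_r,\qquad \xi=2rD\phi .
$$
The definitions and \eqref{E1} give
\begin{equation}\label{S3E1}
g_r=\frac{g\theta^2}{r},\quad \bg_r=\frac{g\mu}{r},\quad m_r=\frac{(1-\mu)\theta^2}{2},\quad Q_r=rw,\quad \xi_r=\frac{\bg\theta}{r},
\end{equation}
\begin{equation}\label{S3E2}
Dm=-\frac{\xi^2}{4g},\qquad D\theta=\frac{g\mu\theta-\xi}{2r},
\end{equation}
\begin{equation}\label{S3E3}
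Dw=\frac{g\mu}{r}\,w+\frac{g}{2r^2}(\theta^2-3\mu)\,\theta,
\end{equation}
\begin{equation}\label{S3E4}
2Q_u=(\bg Q-r\xi)_r .
\end{equation}
The first identity in \eqref{S3E2} is the mass equation of \cite{C86}. It can be checked by noting that $E=Dm+\xi^2/(4g)$ vanishes at $r=0$ and satisfies $E_r=-\theta^2E/r$. The other identities follow by direct differentiation.

We have $0<\bg\le g\le1$ and $0\le\mu<1$, and $g$, $\bg$, $m$ are nondecreasing in $r$. The integral curves of $D$ are the ingoing light rays, which we simply call {\it rays}. They move inward with speed $\bg/2\le1/2$. By \eqref{S3E2}, $m$ is nonincreasing along a ray, and $\int\xi^2du$ over a segment of a ray is at most four times the mass lost on that segment. In particular $M$ is nonincreasing.

If $h$ solves \eqref{E1}, then so does $h(\lambda u,\lambda r)$ for $\lambda>0$. This scaling preserves the values of $g$ and $\mu$, divides $m$ by $\lambda$, and multiplies $w$ by $\lambda$.

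We use the local existence, uniqueness and small data theorems of Christodoulou in the following form.

\begin{proposition}[see \cite{C86}]\label{P1}
Let $h_0\in\calX$.
\begin{enumerate}
\item[(i)] Problem \eqref{E1} has a unique classical solution with $h(u,\infty)=0$ and $\|h(u)\|$ bounded, on a time interval whose length depends only on $\|h_0\|$. Hence $\|h(u)\|$ is locally bounded on $[0,u_*)$, and it is unbounded if $u_*<\infty$.
\item[(ii)] There exists $\e_0>0$ such that $\|h_0\|<\e_0$ implies $u_*=\infty$, $M(u)\to0$, future causal geodesic completeness, and the decay estimates stated in Theorem~\ref{THA}~(ii).
\end{enumerate}
\end{proposition}

\begin{lemma}\label{S3L1}
Let $h_0\in\calX$ and $T<u_*$. Then $h(u,\,\cdot\,)\in\calX$ for $u\le T$. If $\tilde h_0\in\calX$ is close enough to $h_0$, then its solution $\tilde h$ exists on $[0,T]$ and
$$
\sup_{u\le T}\|\tilde h(u)-h(u)\|\le C\|\tilde h_0-h_0\| .
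$$
\end{lemma}

\begin{proof}
On bounded subsets of $\calX$ we have
$$
|\theta|\le\frac{Cr}{(1+r)^2},\qquad g\mu=\frac1r\int_0^rg\theta^2d\rho\le\frac{Cr^2}{(1+r)^3}.
$$
The maps $h\mapsto\theta$ and $h\mapsto g\mu$ are Lipschitz on these sets with the same weights. Hence the right-hand side $F[h]$ of \eqref{S3E3} satisfies
$$
(1+r)^4|F[h]|\le C,\qquad
(1+r)^4\big|F[\tilde h]-F[h]\big|+\big|\bg[\tilde h]-\bg[h]\big|\le C\|\tilde h-h\| .
$$
Differentiating \eqref{S3E3} gives $|Dw_r|\le C|w_r|+C(1+r)^{-4}$, so $(1+r)^4w_r$ is bounded for $u\le T$. The higher derivatives satisfy linear transport equations in the same way, so $h$ is smooth.

If $\tilde D$ is the operator associated with $\tilde h$, then
$$
\tilde D(\tilde w-w)=F[\tilde h]-F[h]+\tfrac12\big(\bg[\tilde h]-\bg[h]\big)w_r .
$$
As long as $\|\tilde h-h\|\le1$, the right-hand side is at most $C(1+r)^{-4}\|\tilde h-h\|$ in absolute value. Since $r$ decreases along rays, Gronwall's inequality gives the stated estimate. Proposition~\ref{P1}~(i) then gives existence up to $T$.
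\end{proof}

A solution which is smooth in $(u,r)$ up to $r=0$ defines a smooth spacetime. Indeed, in double null coordinates normalized on the axis, the equations determine the Taylor series at the axis from the values of $\phi$ there, and they are invariant under reflection. So the series have the required parity.

The next lemma shows that a dispersive solution stays a fixed distance away from forming a trapped surface.

\begin{lemma}\label{S3L2}
If $\mu(u_0,r_0)>1-\delta$ at some point, then $M(u)\ge r_0/3$ for all $u<u_*$.
\end{lemma}

\begin{proof}
By scaling we may take $r_0=1$, and it is enough to consider $u\ge u_0$. Let $r_1(u)<r_2(u)$ be the rays with $r_1(u_0)=0.9$ and $r_2(u_0)=1$. Subscripts $1$ and $2$ denote values on these rays, and a prime denotes $d/du$. Put $y=r_2-2m_2>0$, so that $y(u_0)<\delta$.

We work on the maximal interval on which $r_2\ge0.95$. Since $\bg_1\le\bg_2$, on this interval we have $r_1\ge0.85$ and $\log(r_2/r_1)\le1/4$. Since $2m_1\le2m_1(u_0)<0.9$, we also have $r_2-2m_1\ge0.05$. By \eqref{S3E1},
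$$
\log\frac{g_2}{g_1}=\int_{r_1}^{r_2}\frac{2m_r}{r-2m}\,dr\ge\int_{r_1}^{r_2}\frac{2m_r}{r_2-2m}\,dr=\log\frac{r_2-2m_1}{y}.
$$
Hence $g_1/g_2\le20y$. By \eqref{S3E1} and the Cauchy--Schwarz inequality,
$$
(\xi_2-\xi_1)^2\le\int_{r_1}^{r_2}\frac{g\theta^2}{r}\,dr\int_{r_1}^{r_2}\frac{\bg^2}{gr}\,dr
\le g_2\,\bg_2\log\frac{r_2}{r_1}\le\frac{g_2\bg_2}{4}.
$$
Using \eqref{S3E2} and $\xi_1^2=4g_1|m_1'|$ we obtain
$$
y'=-\frac{\bg_2}{2}+\frac{\xi_2^2}{2g_2}\le-\frac{\bg_2}{4}+\frac{\xi_1^2}{g_2}\le\frac12r_2'+80\,y\,|m_1'| .
$$
The function $J=\exp\{80(m_1(u)-m_1(u_0))\}$ takes values in $[e^{-36},1]$, and $(Jy)'\le\frac12e^{-36}r_2'$. Integrating, we find
$$
y+\tfrac12(1-r_2)\le e^{36}\delta=0.01 .
$$
Thus $r_2\ge0.98$, and the interval under consideration is all of $[u_0,u_*)$. On it $2M\ge2m_2=r_2-y\ge0.97$.
\end{proof}

\section{Decay of the mass}

Throughout this section the solutions satisfy
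\begin{equation}\label{S4E1}
\mu\le1-\delta .
\end{equation}
The letter $C$ denotes absolute constants, which do not depend on the small parameters $\e$ and $a$ below. We scale so that $U=1$, and we put
$$
N(u)=m(u,1-u),\qquad \Xi(u)=\xi(u,1-u).
$$
Thus $N(u)=e^{z(t)-t}$ in the variables \eqref{Emden}. By \eqref{S3E1} and \eqref{S3E2},
\begin{equation}\label{S4E2}
N'=Dm-\big(1-\tfrac12\bg\big)m_r\le-\tfrac14\Xi^2 .
\end{equation}
After scaling, and for $\e$ small, condition \eqref{EU} implies
\begin{equation}\label{S4E3}
M(0)\le\e,\qquad (1+r)^4|w(0,r)|\le\e^{3/2}\ \ \textrm{for}\ r\ge1/20 .
\end{equation}
No smallness is assumed for $r<1/20$.

We first show that the decay of $N$ controls the solution away from the centre.

\begin{lemma}\label{S4L1}
Let $\e$ be small and $T<1$. Let $h$ be a solution on $[0,T]$ which satisfies \eqref{S4E1}, \eqref{S4E3} and
$$
N(u)\le4\e(1-u)^{7/4}\quad\textrm{for}\ 0\le u\le T .
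$$
Then in the region $E=\{0\le u\le T,\ r\ge(1-u)/20\}$ we have
$$
\bg\ge9/10\quad\textrm{and}\quad(1+r)^4|w|\le C\e^{3/2}.
$$
\end{lemma}

\begin{proof}
We claim that
\begin{equation}\label{S4E4}
m\le C\e\min\{r^{7/4},1\}\quad\textrm{in}\ E .
\end{equation}
We have $m\le\e$ everywhere. Let $(u,r)\in E$ and $\rho=\max\{r,1-u\}\le20r$. If $\rho>1/2$, there is nothing more to prove. If $\rho\le1/2$, follow the ray through $(u,\rho)$ back to the time $1-2\rho\in[0,u]$. Its radius at that time is at most $2\rho$. Hence $m(u,r)\le m(u,\rho)\le N(1-2\rho)\le C\e r^{7/4}$, and \eqref{S4E4} follows.

By \eqref{S3E1}, \eqref{S4E1} and an integration by parts,
$$
-\log g\le\frac2\delta\int_r^\infty\frac{m_\rho}{\rho}\,d\rho\le\frac2\delta\int_r^\infty\frac{m}{\rho^2}\,d\rho\le C\e\quad\textrm{in}\ E .
$$
Also $\mu\le C\e$ in $E$, so $\bg\ge9/10$ there. Therefore rays traced backward from $E$ remain in $E$. Along them $|du|\le3|dr|$, and $\int g\mu r^{-1}du\le C\e$ by \eqref{S4E4}.

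Let $W(u)$ be the supremum of $(1+r)^4|w|$ over the part of $E$ with time at most $u$. It is continuous, because $(1+r)^4Dw$ is bounded on $[0,T]$ and backward rays remain in $E$. We have $W(0)\le\e^{3/2}$. Suppose that $W(u)\le\e$, and consider points of $E$ up to time $u$.

For $r\le1$, \eqref{S3E1} and \eqref{S4E4} give $\int_r^{2r}\theta^2d\rho\le C\e r^{7/4}$. So $|\theta|\le C\e^{1/2}r^{3/8}$ at some point of $[r,2r]$. Since $|Q_r|\le\e r(1+r)^{-4}$, it follows that $|Q|\le C\e^{1/2}r^{11/8}$ for $r\le1$, and then $|Q|\le C\e^{1/2}$ for $r\ge1$. Consequently
$$
r^{-2}(\theta^2+3\mu)|\theta|\le C\e^{3/2}\min\{r^{-7/8},r^{-4}\}.
$$
We integrate \eqref{S3E3} along backward rays. For an endpoint with $r\le1$ we use that the last function is integrable on $(0,\infty)$. For an endpoint with $r\ge1$ we use that the time interval has length less than $1$. This gives $W(u)\le C\e^{3/2}\le\e/2$. By continuity the estimate holds up to $u=T$.
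\end{proof}

The following lemma is the main step. It says that a small mass cannot remain near the centre for a time much longer than its own size.

\begin{lemma}\label{S4L2}
There exists an absolute constant $a_0>0$ with the following property. Let $h$ be a solution on $[0,1/2]$ which satisfies \eqref{S4E1}. Assume that for some $a\in(0,a_0]$
$$
N(0)\le a,\qquad |w(0,r)|\le a^{4/3}\ \textrm{on}\ [\tfrac1{20},1],\qquad g(u,1-u)\ge\tfrac9{10}\ \textrm{on}\ [0,\tfrac12].
$$
Then $N(1/2)\le a/4$.
\end{lemma}

\begin{proof}
\underline{Step 1}: Estimates along rays.\\
By \eqref{S4E2} we have $m\le a$ for $r\le1-u$. Hence
\begin{equation}\label{S4E5}
\int_0^{1-u}\theta^2dr\le\frac{2a}{\delta}\quad\textrm{and}\quad g(u,r)\ge\frac9{10}\exp\Big(-\frac{2a}{\delta r}\Big)\ \ \textrm{for}\ r\le1-u .
\end{equation}
Let $\Delta=\{0\le u\le1/2,\ a/8\le r\le1-u\}$. By \eqref{S4E1} and \eqref{S4E5}, there are absolute constants $\Lambda$ and $C_0$ such that $\bg\ge2/\Lambda$ in $\Delta$, and $\bg\ge4/5$ at the points of $\Delta$ with $r\ge C_0a$. Rays traced backward from $\Delta$ remain in $\Delta$, and $|du|\le\Lambda|dr|$ along them.

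Take a point of $\Delta$ with $u\ge1/4$. Its backward ray meets $u=0$ at a radius
$$
r_0\ge\tfrac25\big(\tfrac14-\Lambda C_0a\big)\ge\tfrac1{20}.
$$
There $|\theta|\le Ca^{1/2}$, by \eqref{S4E5} and the bound $|Q_r(0,\,\cdot\,)|\le a^{4/3}$ on $[1/20,1]$. Along this ray, from $r_0$ down to any radius $r\ge a/8$,
$$
\int\frac{g\mu}{\rho}\,du\le C,\qquad
\int\frac{|\xi|}{\rho}\,du\le\Big(\int\xi^2du\Big)^{1/2}\Big(\int\frac{du}{\rho^2}\Big)^{1/2}\le C\Big(\frac ar\Big)^{1/2}.
$$
So \eqref{S3E2} gives $|\theta|\le C(a/r)^{1/2}$ on the ray. Hence $\theta^2+3\mu\le Ca/r$, and \eqref{S3E3} yields
\begin{equation}\label{S4E6}
|w(u,r)|\le Ca^{4/3}+Ca\int_r^{r_0}\frac{|Q|}{\rho^4}\,d\rho ,
\end{equation}
where the integral is taken along the ray. Since $|Q|\le C(a\rho)^{1/2}$ on the ray, we obtain
$$
|w|\le Ca^{4/3}+Ca^{3/2}r^{-5/2}\quad\textrm{in}\ \Delta\cap\{u\ge1/4\}.
$$
Put $P(u)=Q(u,1-u)$. Integrating $Q_r=rw$ we find
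\begin{equation}\label{S4E7}
|Q(u,r)-P(u)|\le Ca^{4/3}+Ca^{3/2}r^{-1/2}\quad\textrm{in}\ \Delta\cap\{u\ge1/4\}.
\end{equation}
Since $|Q(u,a/8)|\le Ca$, this also gives $|P(u)|\le Ca$ for $u\ge1/4$.

\underline{Step 2}: An interval with little radiation.\\
Set $\tau=a^{3/4}$ and $R=a^{7/8}$. By \eqref{S4E2}, $\int_0^{1/2}\Xi^2du\le4a$. The interval $[1/4,1/2]$ contains at least $1/(8\tau)$ nonoverlapping intervals of length $\tau$. One of them, say $I=[u_1-\tau,u_1]$, satisfies $\int_I\Xi^2du\le32a\tau$, and therefore
\begin{equation}\label{S4E8}
\int_I|\Xi|\,du\le6a^{1/2}\tau .
\end{equation}
On the curve $r=1-u$, \eqref{S3E1} and \eqref{S3E2} give
$$
P'=\tfrac12(g\mu-\bg)\theta-\tfrac12\Xi-\big(1-\tfrac12\bg\big)rw .
$$
By Step 1, $|P'|\le|\Xi|+Ca$ on $I$. So the oscillation of $P$ on $I$ is at most $Ca^{5/4}$. Writing $P_1=P(u_1)$, we deduce from \eqref{S4E7} that
\begin{equation}\label{S4E9}
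|Q(u,r)-P_1|\le Ca^{17/16}\quad\textrm{for}\ u\in I,\ R\le r\le1-u .
\end{equation}

\underline{Step 3}: $|P_1|\le Ca^{17/16}$.\\
We integrate \eqref{S3E4} over $[0,R]$ and use $\xi_r=\bg Q/r^2$ on $[R,1-u]$. This gives
$$
(\bg Q)(u,R)+R\int_R^{1-u}\frac{\bg Q}{r^2}\,dr=R\,\Xi(u)+2\frac{d}{du}\int_0^RQ\,dr .
$$
By \eqref{S4E9}, for $u\in I$ the left-hand side equals $b(u)P_1+O(a^{17/16})$, where $b(u)\ge\bg(u,R)\ge4/5$. By \eqref{S4E5},
$$
\Big|\int_0^RQ\,dr\Big|\le Ca^{1/2}R^{3/2}.
$$
Averaging over $I$ and using \eqref{S4E8}, we obtain
$$
\tfrac45|P_1|\le Ca^{17/16}+6Ra^{1/2}+C\frac{a^{1/2}R^{3/2}}{\tau}\le Ca^{17/16}.
$$
Together with \eqref{S4E9} this shows that
\begin{equation}\label{S4E10}
|Q(u,r)|\le Ca^{17/16}\quad\textrm{for}\ u\in I,\ R\le r\le1-u .
\end{equation}

\underline{Step 4}: Propagation of \eqref{S4E10} down to $r=a/8$.\\
Consider the set
$$
S=\{(u,r)\ |\ a/8\le r\le R,\ u_1-\Lambda r\le u\le u_1\}.
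$$
Since $\Lambda R\le\tau$, its points have $u\in I$. If $(u,r)\in S$, then the segment $\{u\}\times[r,R]$ lies in $S$. The backward ray from $(u,r)$ also lies in $S$ until it reaches the radius $R$.

Let $q(r)$ be the maximum of $|Q|$ over the points of $S$ with radius $r$. We split the integral in \eqref{S4E6} at $\rho=R$ and use $|Q|\le C(a\rho)^{1/2}$ for $\rho\ge R$. In $S$ this gives
$$
|w(u,r)|\le Ca^{4/3}+Ca^{3/2}R^{-5/2}+Ca\int_r^R\frac{q(\rho)}{\rho^4}\,d\rho .
$$
We integrate $Q_r=rw$ over $[r,R]$. By \eqref{S4E10}, Fubini's theorem and the equality $a^{3/2}R^{-1/2}=a^{17/16}$,
$$
q(r)\le Ca^{17/16}+Ca\int_r^R\frac{q(\rho)}{\rho^2}\,d\rho .
$$
Since $a\int_{a/8}^\infty\rho^{-2}d\rho=8$, Gronwall's inequality gives $q\le Ca^{17/16}$. Hence $|Q(u_1,r)|\le Ca^{17/16}$ for all $r\in[a/8,1-u_1]$.

Finally, $m<r/2$ implies $m(u_1,a/8)<a/16$. Therefore
$$
N(1/2)\le N(u_1)\le\frac a{16}+\frac12\int_{a/8}^{1-u_1}\frac{Q(u_1,r)^2}{r^2}\,dr\le\frac a{16}+Ca^{9/8}\le\frac a4,
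$$
provided that $a_0$ is small.
\end{proof}

\begin{proposition}\label{S4P}
Let $\e$ be small. Let $h$ be a solution on $[0,1]$ which satisfies \eqref{S4E1} and \eqref{S4E3}. Then
$$
z(t)\le\log(4\e)-\tfrac34t\ \ \textrm{for all}\ t\ge0,\qquad\textrm{and}\qquad\|h(1)\|\le C\e^{3/2}.
$$
\end{proposition}

\begin{proof}
Let $u^{(j)}=1-2^{-j}$. We prove by induction that
\begin{equation}\label{S4E11}
N(u^{(j)})\le\e\,2^{-7j/4}.
\end{equation}
This holds for $j=0$. Assume that it holds for $0,\dots,j$. Since $N$ is nonincreasing, $N(u)\le4\e(1-u)^{7/4}$ on $[0,u^{(j+1)}]$. So Lemma~\ref{S4L1} applies with $T=u^{(j+1)}$.

Put $\ell=2^{-j}$ and $\tilde h(u,r)=h(u^{(j)}+\ell u,\ell r)$, which corresponds to a translation of $t$ by $j\log2$. Let $a=\e\ell^{3/4}$. Then $\tilde N(0)\le a$, and $\tilde g(u,1-u)\ge9/10$ for $u\le1/2$. Moreover, for $r\ge1/20$,
$$
|\tilde w(0,r)|\le C\e^{3/2}\ell\le\e^{4/3}\ell=a^{4/3}.
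$$
Lemma~\ref{S4L2} gives $N(u^{(j+1)})\le\ell a/4\le\e(\ell/2)^{7/4}$. This proves \eqref{S4E11}.

Hence $N(u)\le4\e(1-u)^{7/4}$ for all $u<1$, which is the stated bound on $z$. Lemma~\ref{S4L1} now holds for every $T<1$. Fixing $r>0$ and letting $u\to1$, we obtain $(1+r)^4|w(1,r)|\le C\e^{3/2}$.
\end{proof}

\section{Proof of Theorem~\ref{THA}}

We fix $\e\in(0,1/20)$ so small that \eqref{EU} implies \eqref{S4E3} after scaling, that the results of Section~4 hold, and that $C\e^{3/2}<\e_0$ in Proposition~\ref{S4P}.

\begin{proof}[Proof of Theorem~\ref{THA} (i)--(iii)]
(i) This follows from Lemma~\ref{S3L2}.

(ii) After scaling we have $U=1$. Since $h_0\notin\calC$, \eqref{S4E1} holds, and Proposition~\ref{S4P} gives $\|h(1)\|<\e_0$. We conclude by Proposition~\ref{P1}~(ii), applied on the cone $u=1$.

(iii) The set $\calC$ is open by Lemma~\ref{S3L1}. Let $h_0\in\calD$, choose $U$ satisfying \eqref{EU}, and scale so that $U=1$. By (i), $h_0\notin\calC$. As in (ii), we get $\|h(1)\|<\e_0$. By Lemma~\ref{S3L1}, the solutions with nearby data exist up to $u=1$ and satisfy the same strict inequality. They are dispersive by Proposition~\ref{P1}~(ii). Thus $\calD$ is open, and clearly $0\in\calD$.

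Finally, let $h_1,h_2\in\calX$ with $h_2\ne0$, and put $\theta_i=h_i-\bar h_i$. If $\theta_2$ vanished identically, then $h_2$ would be constant, hence zero by (H1). So $\theta_2(r)\neq0$ for some $r>0$. For the data $h_1+sh_2$, dominated convergence gives
\begin{equation}\label{S5E1}
1-\mu(0,r)=\frac1r\int_0^r\exp\Big(-\int_{r'}^r(\theta_1+s\theta_2)^2\frac{d\rho}{\rho}\Big)dr'\to0\quad\textrm{as}\ s\to\infty .
\end{equation}
Hence $h_1+sh_2\in\calC$ for large $s$, and $\calC$ is nonempty.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THA} (iv)]
Let $h_0\in\calN$. Then \eqref{S4E1} holds because $h_0\notin\calC$, and $u_*\le U$ by (ii). It remains to show that the breakdown at $u_*$ is a curvature singularity and that it is naked. In this proof the constants may depend on $h_0$.

\underline{Step 1}: The solution is bounded away from the centre.\\
Fix $r_1>0$. Backward rays from $\{r\ge r_1\}$ stay in this set, and along them
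$$
\int|\xi|\,du\le2\big(M(0)u_*\big)^{1/2}.
$$
Since $|\theta(0,r)|\le C/r$ and $\mu\le2M(0)/r$, we obtain from \eqref{S3E2}, and then from \eqref{S3E3}, that
\begin{equation}\label{S5E2}
|\theta|\le\frac{C(r_1)}{r},\qquad|w|+|Dw|\le\frac{C(r_1)}{r^4}\qquad\textrm{for}\ r\ge r_1,\ u<u_* .
\end{equation}

\underline{Step 2}: The curvature is unbounded.\\
Suppose that $m\le Cr^3$ for all $u<u_*$. Let $K(u)=\sup_r|w(u,r)|$. From $Q_r=rw$ we get $|\theta|\le Kr/2$ and $|\theta_r|\le3K/2$. So $|\theta|\ge|\theta(r)|/2$ on an interval of length $|\theta(r)|/(3K)$ to the left of $r$. Hence
$$
|\theta(r)|^3\le12K\int_0^r\theta^2d\rho\le\frac{24Km}{\delta}\le CKr^3 .
$$
As $\mu\le Cr^2$, \eqref{S3E3} gives $|Dw|\le CK$ for $r\le1$. By \eqref{S5E2} and Gronwall's inequality, $K$ is bounded on $[0,u_*)$. Using \eqref{S5E2} again, $\|h(u)\|$ is bounded, which contradicts Proposition~\ref{P1}~(i).

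Therefore $m/r^3\to\infty$ along a sequence $(u_n,r_n)$. Necessarily $r_n\to0$, because $m<r/2$. Also $u_n\to u_*$, because $m/r^3$ is bounded on compact time intervals.

Let $\gamma$ be the metric on the $(u,r)$-plane and $\kappa$ its Gauss curvature. The Kretschmann scalar of $\mathbf g$ equals
$$
4\kappa^2+\frac{8}{r^2}\,\nabla^a\nabla^br\,\nabla_a\nabla_br+\frac{16m^2}{r^6}.
$$
The Einstein equations give
$$
\nabla_a\nabla_br=\frac m{r^2}\gamma_{ab}-r\Big(\partial_a\phi\,\partial_b\phi-\frac12\gamma_{ab}\,\partial^c\phi\,\partial_c\phi\Big),
$$
and the square of this tensor is $2m^2r^{-4}+\frac12r^2(\partial^c\phi\,\partial_c\phi)^2$. So the Kretschmann scalar is at least $32m^2/r^6$, and it tends to infinity along $(u_n,r_n)$.

\underline{Step 3}: Null infinity is incomplete.\\
Along past-directed causal curves both $u$ and $r+u/2$ are nonincreasing. Hence $\{0\le u<u_*\}$ is a globally hyperbolic development of the data, and it is contained in the maximal one.

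Let $r_0>u_*$, and let $\Gamma$ be the ingoing radial null geodesic leaving $(0,r_0)$ with tangent $D$. It satisfies $r\ge r_0/2$ for $u<u_*$. A direct computation gives $\nabla_DD=(D\log g-\frac12\bg_r)D$. So the affine length of $\Gamma\cap\{u<u_*\}$ is
$$
\int_0^{u_*}\frac{g}{g(0,r_0)}\exp\Big(-\frac12\int_0^u\bg_r\,du'\Big)du\le\frac{u_*}{g(0,0)},
$$
which is bounded independently of $r_0$.

Suppose that $\Gamma$ could be continued in the maximal development to a point $p$ corresponding to $u=u_*$. For large $n$, take the point $(u_n,r_n)$ with the same angular coordinates as $\Gamma$. It is joined to $\Gamma$ by an outgoing null segment, so it lies in the causal past of $p$. By global hyperbolicity, the part of this causal past to the future of the initial cone is compact. The Kretschmann scalar is then bounded on it, contrary to Step 2.

Hence all these geodesics terminate at $u=u_*$ with uniformly bounded affine length, and the development contains a naked singularity.
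\end{proof}

\section{The threshold of dispersion}

\begin{proof}[Proof of Corollary~\ref{C0}]
(i) Since $\calD$ is open, we have $s_*>0$ and $h_0^{s_*}\notin\calD$. The datum $h_0^{s_*}$ is a limit of elements of $\calD$, while $\calC$ is open and disjoint from $\calD$. So $h_0^{s_*}\notin\calC$, and therefore $h_0^{s_*}\in\calN$.

The convergence on compact subintervals of $[0,u_*)$ follows from Lemma~\ref{S3L1}. In particular $m/r^3$ converges at each of the points $(u_n,r_n)$ found in Step 2 of the previous proof. Hence the supremum of $m/r^3$ for the solution $h^s$ tends to infinity as $s\uparrow s_*$, and so does that of the Kretschmann scalar.

(ii) The path $s\mapsto h_1+sh_2$ starts in $\calD$. By \eqref{S5E1} it lies in $\calC$ for large $s$, so it leaves $\calD$. The conclusion follows from (i).
\end{proof}

\end{document}
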